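\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\fsl}{\mathfrak{sl}}
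\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bs}{\backslash}
\newcommand{\mb}{\overline{m}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Higher-rank rigidity of compact Clifford--Klein forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G/H$ be a homogeneous space of reductive type with
$\rank_\R G-\rank_\R H\geq2$. We prove that a compact Clifford--Klein form
$\Gamma\bs G/H$ is standard whenever $G$ is simple or $\Gamma$ is
irreducible. For simple $G$, this proves Kobayashi's conjecture in real
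corank at least two and classifies the spaces in this range that have
compact Clifford--Klein forms. We deduce that $\SL(n,\K)/H$, for
$\K=\R,\C,\mathbb H$, has no compact Clifford--Klein form for any noncompact
proper reductive subgroup $H$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G/H$ be a homogeneous space of reductive type. If a discrete subgroup
$\Gamma$ of $G$ acts on $G/H$ properly, freely and cocompactly, the closed
manifold $\Gamma\bs G/H$ is called a compact Clifford--Klein form. It is
called \emph{standard} if a finite-index subgroup of $\Gamma$ is a uniform
lattice in a closed reductive subgroup $L$ of $G$ which acts properly and
cocompactly on $G/H$. The central problem on the existence of such manifolds
is the following:

\begin{conj}[Kobayashi {\cite[Conj.~4.3]{Kob01}}]\label{conj}
If $G/H$ has a compact Clifford--Klein form, then it has a standard one.
\end{conj}

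We call $s=\rank_\R G-\rank_\R H$ the \emph{real corank} of $G/H$. If $s=0$,
only finite groups act properly \cite{Kob89}. If $s=1$, there are
nonstandard compact Clifford--Klein forms, even with $\Gamma$ Zariski dense
in a simple group $G$ (\cite{Kas12}, \cite{MST}). We show that this
flexibility disappears for $s\geq2$.

\begin{thm}\label{thm:simple}
Let $G/H$ be a homogeneous space of reductive type such that $G$ is simple and
$s\geq2$. Then every compact Clifford--Klein form of $G/H$ is standard.
If $H$ is noncompact, the following two conditions are equivalent:
\begin{enumerate}
\item[\textup{(A)}] $G/H$ has a compact Clifford--Klein form.
\item[\textup{(B)}] $\h$ is the direct sum of a compact ideal and an ideal
$\h_0$ such that $(\g,\h_0)$ is isomorphic to a pair in
Table~\ref{table:main}.
\end{enumerate}
\end{thm}

\begin{table}[ht]
\centering
\begin{tabular}{llll}\toprule
$\g$ & $\h_0$ & $\fl$ & $s$\\ \midrule
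$\so(4n,4)$ $(n\geq1)$ & $\fsp(n,1)$ & $\so(4n,3)$ & $3$\\
$\so(8,8)$ & $\spin(8,1)$ & $\so(8,7)$ & $7$\\
$\so(4,3)$ & $\so(4,1)$ & $\g_{2(2)}$ & $2$\\
$\so(8,\C)$ & $\so(7,1)$ & $\spin(7,\C)$ & $3$\\ \bottomrule
\end{tabular}
\medskip
\caption{The pairs in (B), and the Lie algebra of $L$}\label{table:main}
\end{table}

\begin{cor}\label{cor:SL}
Let $\K=\R$, $\C$ or $\mathbb H$, and let $\SL(n,\K)/H$ be of reductive type.
If $H$ is a noncompact proper subgroup, then $\SL(n,\K)/H$ has no compact
Clifford--Klein form.
\end{cor}

Theorem~\ref{thm:simple} comes from a rigidity theorem for all reductive $G$.
Let $\mathbf Z$ be the identity component of the Zariski closure of $\Gamma$.
By analogy with lattices, we call $\Gamma$ \emph{irreducible} if
$\Lie\mathbf Z(\R)$ has a noncompact simple quotient, and
$\Gamma\cap\mathbf Z$ acts with finite kernel on every such quotient.

\begin{thm}\label{thm:irred}
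Let $G/H$ be a homogeneous space of reductive type with $s\geq2$, and let
$\Gamma\bs G/H$ be a compact Clifford--Klein form. If $\Gamma$ is irreducible,
then $\Gamma\bs G/H$ is standard, with $L$ semisimple of real rank $s$.
\end{thm}

\begin{rem}
Products of nonstandard forms show that irreducibility is needed in
Theorem~\ref{thm:irred}. For simple $G$, Conjecture~\ref{conj} is now reduced
to $s=1$, where $\Gamma$ is an Anosov subgroup by \cite{KT}. That case
contains the space form conjecture, and we settle it only for
$G=\SL(n,\K)$. We do not treat incomplete manifolds locally modelled on $G/H$.
\end{rem}

\begin{rem}
Earlier work on Conjecture~\ref{conj} consists mainly of obstructions, each
of which excludes certain families of spaces. They come from
\begin{enumerate}[(i)]
\item the Cartan projection (\cite{Kob89}, \cite{Kob92}, \cite{Ben96});
\item cohomology (\cite{Tho}, \cite{Mor17}, \cite{Mor19});
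\item cocycle superrigidity (\cite{Zim94}, \cite{LZ95});
\item decay of matrix coefficients (\cite{Mar97}, \cite{Sha00});
\item sharpness and Anosov representations (Kassel--Tholozan \cite{KT});
\item homotopy theory of sphere bundles (Kassel--Morita--Tholozan \cite{KMT}).
\end{enumerate}
Our starting point was Morita's paper \cite{Mor19}, which determines the
symmetric spaces reached by one of the obstructions (ii).
Corollary~\ref{cor:SL} was known for particular subgroups. Even the block
$H=\SL(m,\K)$, a test case since the early 1990s, was completed only in
\cite{KT} and \cite{KMT}. The examples in Table~\ref{table:main} are known
(see \cite{KY05}). Standard forms were classified, under additional
hypotheses, by Boche\'nski--Tralle \cite{BT}.
\end{rem}

Let us outline the proof for Zariski dense $\Gamma$. Let $A\supset A_H$ be
maximal split tori of $G$ and $H$. The group $A/A_H\simeq\R^s$ acts on
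$\Gamma\bs G/A_H$, which is usually not compact. A variational argument
produces a Bowen--Margulis--Sullivan measure whose parameter is
\emph{negative} on the positive roots of $H$, and such a measure has finite
mass on $\Gamma\bs G/A_H$ (Section~\ref{sec:measure}). If $s\geq2$, typical
orbits recur along walls of the Weyl chamber. This gives the measure extra
symmetries, and forces $\Gamma$ to be a lattice (Section~\ref{sec:walls}).

The closest earlier result is due to Fr\k{a}czyk--Lee \cite{FL}. They classify
the Zariski dense groups with a finite Bowen--Margulis--Sullivan measure on
$\Gamma\bs G$ itself, in analogy with theorems of Kleiner--Leeb \cite{KL06}
and Quint \cite{Qui05}. Our conformal measures are built by a variant of the
method of Patterson \cite{Pat76} and Quint \cite{Qui02b}; see \cite{KZ} for
related measures for transverse groups. Step~1 of Proposition~\ref{prop:wall}
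adapts the product lemma of Einsiedler--Katok \cite{EK03}, and Step~3 follows
an idea in \cite{FL}. Lemma~\ref{lem:facet} is inspired by the synchronizing
time change of \cite{KKR11}. The sharpness theorem of \cite{KT} is used
throughout.

\section{Preliminaries}

\subsection{Notation}

Reductive type means that $G$ is a linear reductive Lie group with Cartan
involution $\theta$, and that $H$ is a closed $\theta$-stable subgroup with
finitely many components. After passing to subgroups of finite index, we may
assume that $G$ and $H$ are connected and that $\Gamma$ is torsion-free. We
realize $G$ as the identity component of a real algebraic group.

Write $\g=\fk\oplus\p$, $K=G^\theta$ and $d(G)=\dim\p$. Objects attached to a
$\theta$-stable subgroup carry a subscript. Choose maximal abelian subspaces
$\fa_H\subset\p_H$ and $\fa\subset\p$ with $\fa_H\subset\fa$. Let $W$ be the
Weyl group and $M=Z_K(\fa)$. An invariant form on $\g$ gives an inner product
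on $\fa$, by which we identify $\fa^*$ with $\fa$. Let $\q$ be the orthogonal
complement of $\fa_H$ in $\fa$, and $a\mapsto a^\perp$ the projection to $\q$.
Thus $\dim\q=s$.

A closed Weyl chamber $\fa^+$ determines the simple roots $\Delta$, the half
sum $\rho$ of the positive roots with multiplicities, the groups $P=MAN$ and
$P^-=MAN^-$, and the Cartan projection $\mu:G\to\fa^+$. We write $a_+$ for the
point of $Wa\cap\fa^+$, and $\|g\|=|\mu(g)|$. One has
$|\mu(g_1gg_2)-\mu(g)|\leq\|g_1\|+\|g_2\|$. The letters $C$ and $\varepsilon$
denote positive constants which may change from line to line.

Put $\F=G/P$ and $\F^-=G/P^-$. The pairs $(gP,gP^-)$ are called
\emph{opposite}; they form a Zariski open set. The Iwasawa cocycles are
defined, for $k\in K$, by
\[
gk\in K\exp(\sigma(g,kP))N,\qquad gk\in K\exp(\sigma^-(g,kP^-))N^-.
\]
Their norms are at most $\|g\|$. Put $\sigma(g)=\sigma(g,P)$,
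$\sigma^-(g)=\sigma^-(g,P^-)$ and $\delta(g,\xi)=\mu(g)-\sigma(g,\xi)$.
The following standard properties are read off from highest weight
representations (cf.\ \cite[Ch.~6]{BQ16}).
\begin{enumerate}
\item[(I1)] $\delta(g,\xi)$ is a nonnegative combination of simple roots.
For $g=k\exp(\mu(g))k'$, it stays bounded as long as $(k'\xi,P^-)$ stays in a
compact set of opposite pairs.
\item[(I2)] Fix $g\in G$ and $\alpha\in\Delta$. If
$\alpha(\mu(g_n))\to\infty$ and $\delta(g_n,\xi_n)$ is bounded, then the
coefficient of $\alpha$ in $\delta(gg_n,\xi_n)-\delta(g_n,\xi_n)$ tends to $0$.
\item[(I3)] For $n\in N$, the vector $-\sigma^-(n)$ is a nonnegative
combination of simple roots, and $\|n\|\leq C(1+|\sigma^-(n)|)$. In
particular, $g\mapsto(\sigma(g),\sigma^-(g))$ is a proper map on $G$.
\end{enumerate}

\subsection{Proper cocompact actions}

\begin{fact}[{\cite{Ben96}, \cite{Kob96}, \cite[Cor.~5.5]{Kob89}}]\label{fact:cd}
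A torsion-free discrete subgroup $\Gamma$ acts properly on $G/H$ if and only
if $\operatorname{dist}(\mu(\gamma),\mu(H))\to\infty$ as $\gamma\to\infty$.
If so, its cohomological dimension is at most $d(G)-d(H)$, with equality if
and only if the action is cocompact.
\end{fact}

\begin{fact}[{\cite[Th.~1.5]{KT}}]\label{fact:sharp}
If $\Gamma$ acts properly and cocompactly on $G/H$, then $\Gamma$ is finitely
generated and quasi-isometrically embedded in $G$, and
\[
|(w\mu(\gamma))^\perp|\geq\varepsilon\|\gamma\|-C
\qquad(\gamma\in\Gamma,\ w\in W).
\]
\end{fact}

\begin{fact}[{\cite[\S1.2, Cor.~1]{Ben96}}]\label{fact:benoist}
Suppose that $G$ is semisimple, $G/H$ is noncompact, and $\mu(H)$ contains
every $a\in\fa^+$ with $(-a)_+=a$. Then $G/H$ has no compact Clifford--Klein
form.
\end{fact}

\subsection{The growth indicator}

For a discrete subgroup $\Gamma$ and an open cone $\mathcal C\subset\fa$, let
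$\tau_{\mathcal C}$ be the abscissa of convergence of $\sum e^{-t\|\gamma\|}$,
summed over the pairs $(\gamma,w)\in\Gamma\times W$ with
$w\mu(\gamma)\in\mathcal C$. Put
\[
\Psi(a)=|a|\inf_{\mathcal C\ni a}\tau_{\mathcal C},\qquad\Psi(0)=0.
\]
This is the $W$-invariant extension of Quint's growth indicator \cite{Qui02a}.
It is upper semicontinuous, positively homogeneous and at most $C|a|$. It is
nonnegative on the asymptotic cone of $W\mu(\Gamma)$ and equals $-\infty$
elsewhere. It is even, since $\Gamma=\Gamma^{-1}$.

Let $Q$ be continuous and positively homogeneous on $\fa$. Covering by
finitely many cones, we see that $\sum e^{-Q(w\mu(\gamma))}$ converges over
any closed cone on whose nonzero points $Q>\Psi$. It diverges over any open
cone containing a point where $Q<\Psi$.

\section{A finite measure on $\Gamma\bs G/A_H$}\label{sec:measure}

In this section and the next, we prove the following:

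\begin{thm}\label{thm:dense}
Let $\Gamma\bs G/H$ be a compact Clifford--Klein form with $s\geq2$, where
$\Gamma$ is torsion-free, irreducible and Zariski dense in $G$. Let $S$ be the
adjoint group of the sum of the noncompact simple ideals of $\g$. Then
$\Gamma$ projects isomorphically onto a uniform lattice of $S$, and
$\rank_\R S=s$.
\end{thm}

These hypotheses are in force until the end of Section~\ref{sec:walls}.

\subsection{Choice of the parameter}

Fix a system of positive roots of $H$. The chamber $\fa^+$ is chosen in the
next lemma.

\begin{lem}\label{lem:psi}
There are a chamber $\fa^+$ with $N_H\subset N$ and $N_H^-\subset N^-$, a
vector $v\in\fa^+$ with $v^\perp\neq0$, and $\psi\in\fa$ such that:
\begin{enumerate}
\item[\textup{(1)}] $\ip\psi\beta<0$ for every positive root $\beta\in\fa_H$
of $H$;
\item[\textup{(2)}] $\Psi(v)=\psi(v)$, and $\Psi(a)<\psi(a)$ for all other
$a\in v+\fa_H$;
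\item[\textup{(3)}] $\ip{v-\psi}\alpha>0$ for all $\alpha\in\Delta$;
\item[\textup{(4)}] $\Psi(a)\leq\psi(a)+|v||a|-\ip va$ for all $a\in\fa^+$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\Phi(a)=\Psi(a)+\ip\rho{a_+}$ is even, $W$-invariant and
independent of the chamber. For $\chi\in\fa_H$, put
\[
F_\chi(a)=\Phi(a)+\ip\chi a-\tfrac12|a^\perp|^2\qquad(a\in\fa).
\]
By Fact~\ref{fact:sharp}, $F_\chi$ tends to $-\infty$ at infinity, so it has a
maximum $V(\chi)$. Since $[\Gamma,\Gamma]$ is infinite, $\Phi(a)>0$ for some
$a$. Evaluating $F_\chi$ at small multiples of $\pm a$ gives $V(\chi)>0$.

The function $V$ is convex on $\fa_H$. Choose a point $\chi$ where it is
differentiable, such that $\ip\chi\beta>|\rho||\beta|$ for all positive roots
$\beta$ of $H$. Let $v=v_H+v^\perp$ maximize $F_\chi$. Then $v\neq0$, and
$v^\perp\neq0$ by Fact~\ref{fact:sharp}. The $\fa_H$-component of any
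maximizer is a subgradient of $V$ at $\chi$. Hence $v$ is the only maximizer
in $v+\fa_H$. Maximality along the ray of $v$ gives
\begin{equation}\label{eq:radial}
\Phi(v)+\ip\chi v=|v^\perp|^2.
\end{equation}

The reflection of $\fa_H$ in a root $\beta$ of $H$ is the restriction of some
$w\in W$. For positive $\beta$, the inequality $F_\chi(wv)\leq F_\chi(v)$
gives $\beta(v_H)\geq0$. So $u=v_H+\chi$ satisfies $\beta(u)>0$. Next,
\[
\Phi(a)-\tfrac12|a-u|^2
=F_\chi(a)-\tfrac12|a-a^\perp-v_H|^2+\text{constant},
\]
so $v$ also maximizes the left-hand side. In particular
$\ip{wv}u\leq\ip vu$ for all $w\in W$. Hence $u$ and $v$ lie in a common
closed chamber, which we take as $\fa^+$. Since $u$ is strictly dominant for
$H$, we have $N_H\subset N$ and $N_H^-\subset N^-$. Put
\[
\psi=v-u-\rho=v^\perp-\chi-\rho.
\]
Then (1) and (3) are clear, and $\Psi(v)=\psi(v)$ by \eqref{eq:radial}. For
$a\in v+\fa_H$ with $a\neq v$,
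\[
\Psi(a)+\ip{\rho+\chi}a\leq\Phi(a)+\ip\chi a<|v^\perp|^2=\ip{v^\perp}a,
\]
which proves (2). Finally, for $|a|=|v|$ we have
$\Phi(a)+\ip ua\leq\Phi(v)+\ip uv=|v|^2$. This gives (4) by homogeneity.
\end{proof}

\subsection{Conformal measures}

The formula $g*\kappa=g_*(e^{-\psi(\sigma(g,\cdot))}\kappa)$ defines an action
of $G$ on finite measures on $\F$. Fix a minimal nonempty closed
$\Gamma$-invariant subset $\Lambda\subset\F$. It is Zariski dense. So is each
of its nonempty open subsets, because finitely many translates of such a
subset cover $\Lambda$.

\begin{lem}\label{lem:PS}
There is a probability measure $\nu$ with support $\Lambda$ such that
$\gamma*\nu=\nu$ for all $\gamma\in\Gamma$.
\end{lem}

\begin{proof}
Put $Q(a)=\psi(a)+2(|v||a|-\ip va)$. On $\fa^+$ we have $Q\geq\Psi$, with
equality exactly on the ray of $v$. Thus
$\sum_\gamma e^{-Q(\mu(\gamma))-t\|\gamma\|}$ has abscissa of convergence $0$.
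By Patterson's lemma \cite[Lem.~3.1]{Pat76}, there is a positive nondecreasing
function $h$, with $h(r+1)/h(r)\to1$ as $r\to\infty$, such that the series
diverges at $t=0$ once its terms are multiplied by $h(\|\gamma\|)$. The part
of the new series outside any open cone around $v$ still converges at $t=0$.

Take any probability measure $\kappa$ with support $\Lambda$. For $t>0$, put
\[
\omega_t(\gamma,\xi)=h(\|\gamma\|)
\exp\bigl(-Q(\mu(\gamma))-t\|\gamma\|-\ip{v-\psi}{\delta(\gamma,\xi)}\bigr).
\]
Normalize $\omega_t(\gamma,\xi)\,d\kappa(\xi)$ to a probability measure on
$\Gamma\times\Lambda$. Let $\nu_t$ be its image under
$(\gamma,\xi)\mapsto\gamma\xi$, and let $\nu$ be a limit of $\nu_t$ as
$t\to0$.

By (I1) and Lemma~\ref{lem:psi}\,(3),
$\ip{v-\psi}\delta\geq\varepsilon|\delta|$. By (I1), the Zariski density of
$\Lambda$ and compactness,
$\int e^{-\ip{v-\psi}{\delta(\gamma,\xi)}}d\kappa(\xi)$ is bounded below
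independently of $\gamma$. Therefore, as $t\to0$, the laws of
$\delta(\gamma,\xi)$ are tight, while $\|\gamma\|\to\infty$ and
$\mu(\gamma)/\|\gamma\|\to v/|v|$ in probability. Now rewrite the exponent in
$\omega_t$ as
\[
-\psi(\sigma(\gamma,\xi))-\ip v{\delta(\gamma,\xi)}
-2\bigl(|v|\|\gamma\|-\ip v{\mu(\gamma)}\bigr)-t\|\gamma\|.
\]
Replace $\gamma$ by $\gamma_0\gamma$ for a fixed $\gamma_0\in\Gamma$. The
changes in the last three terms are bounded and tend to $0$ in probability.
For the second term this is (I2), applied to the roots with $\alpha(v)>0$. For
the third it holds because $|v||a|-\ip va$ has zero differential on the ray of
$v$. The first term changes by $-\psi(\sigma(\gamma_0,\gamma\xi))$. In the
limit we obtain $\gamma_0*\nu=\nu$. The support is $\Lambda$ by minimality.
\end{proof}

Since $\Psi$ is even, the same argument applies to $(-\fa^+,-v,-\psi)$. It
gives a probability measure $\nu^-$ on $\F^-$, with minimal support, such that
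$\gamma_*(e^{\psi(\sigma^-(\gamma,\cdot))}\nu^-)=\nu^-$. In the coordinates
$(\xi,\eta,a)=(gP,gP^-,\sigma(g))$ on $G/M$, put
\begin{equation}\label{eq:BMS}
dm=e^{\psi(\sigma(g)-\sigma^-(g))}\,d\nu(\xi)\,d\nu^-(\eta)\,da.
\end{equation}
This lifts to a nonzero Radon measure on $G$ which is left $\Gamma$-invariant
and right $MA$-invariant. We also write $m$ for the induced measure on
$\Gamma\bs G$.

\subsection{Finiteness}

The group $H$ acts properly and cocompactly on $\Gamma\bs G$. So
$Z=\Gamma\bs G/A_H$ is a manifold, and $G=\Gamma\Omega N_HA_H$ for some
compact $\Omega\subset G$. The group $\q$ acts on $Z$ by
$x\cdot z=x\exp z$. Choose a Borel section $\varsigma:Z\to\Gamma\bs G$ with
values in the image of $\Omega N_H$. By properness, it maps compact sets to
relatively compact sets. In the coordinates
$(x,a)\mapsto\varsigma(x)\exp a$, $a\in\fa_H$, we have $m=\mb\otimes da$ for a
$\q$-invariant measure $\mb$ on $Z$. Let $\ell(x)$ be the minimum of $\|g\|$
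over the representatives $g$ of $\varsigma(x)$.

\begin{lem}\label{lem:finite}
We have $\mb\{\ell\geq R\}\leq Ce^{-\varepsilon R}$ for $R\geq0$. In
particular, $\mb$ is finite.
\end{lem}

\begin{proof}
Thicken the section by the unit ball of $\fa_H$. It then suffices to bound the
$m$-measure of the set of $g=g_1n$, where $g_1$ lies in a fixed compact set
and $n\in N_H$ satisfies $\|n\|\geq R-C$. On this set, $\sigma(g)$ and
$\sigma^-(g)-\sigma^-(n)$ are bounded. The vector $\sigma^-(n)$ can be
computed in $H$, since $N_H^-\subset N^-$. By (I3) for $H$ and
Lemma~\ref{lem:psi}\,(1), the density in \eqref{eq:BMS} is at most
$Ce^{-\varepsilon\|n\|}$. As $\nu$ and $\nu^-$ are finite, the claim follows.
\end{proof}

We normalize $\mb(Z)=1$. Define $c(x,z)\in z+\fa_H$ by
\[
\varsigma(x)\exp c(x,z)=\varsigma(x\cdot z)\qquad(x\in Z,\ z\in\q).
\]
Then $c(x,z+z')=c(x,z)+c(x\cdot z,z')$. Suppose that $g\exp a=\gamma g'$ with
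$\gamma\in\Gamma$, $a\in\fa$ and $\|g\|,\|g'\|\leq R$. Then
$|\mu(\gamma)-a_+|\leq2R$, and Fact~\ref{fact:sharp} gives
\begin{equation}\label{eq:return}
|a|\leq C(|a^\perp|+R+1).
\end{equation}
In particular, $|c(x,z)|\leq C(|z|+\ell(x)+\ell(x\cdot z)+1)$, so
$c(\cdot,z)$ is square integrable.

\subsection{The drift}

\begin{lem}\label{lem:count}
Let $z\in\q$. The following hold with $C$ independent of $z$.
\begin{enumerate}
\item[\textup{(1)}] For $R\geq0$ and a Borel set $\mathcal A\subset\fa$,
\[
\mb\{x:\ell(x),\ell(x\cdot z)\leq R,\ c(x,z)\in\mathcal A\}
\leq Ce^{CR}\sum e^{-\psi(w\mu(\gamma))},
\]
where the sum is over the pairs $(\gamma,w)$ with
$\operatorname{dist}(w\mu(\gamma),\mathcal A)\leq2R+2$.
\item[\textup{(2)}] The sum of $e^{-\psi(\mu(\gamma))}$ over the $\gamma$ with
$|\mu(\gamma)^\perp-z|\leq1$ is at most $C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) After thickening, we have to bound the measure of the set of $g$ such that
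$g\exp a=\gamma g'$ for some $a\in\mathcal A$ and $\gamma\in\Gamma$, with
$\|g\|,\|g'\|\leq R+1$. Here $|a-w\mu(\gamma)|\leq2R+2$ for some $w$, and
$\sigma(\gamma^{-1},gP)=\sigma(g')-a-\sigma(g)$. Thus $gP$ lies in
\[
O=\{\xi:|\sigma(\gamma^{-1},\xi)+w\mu(\gamma)|\leq4R+4\}.
\]
From $1\geq\nu(\gamma^{-1}O)=\int_Oe^{-\psi(\sigma(\gamma^{-1},\xi))}d\nu$ we
get $\nu(O)\leq Ce^{CR-\psi(w\mu(\gamma))}$. Now use \eqref{eq:BMS} and sum
over $(\gamma,w)$.

(2) By Zariski density and compactness, there are $\varepsilon>0$ and a
compact $K$-invariant set $\mathcal O$ of opposite pairs such that, for all
$\xi_1,\eta_1,\eta_2$,
\[
\nu^-\{\eta:(\xi_1,\eta)\in\mathcal O\}\geq\varepsilon,\qquad
\nu\{\xi:(\xi,\eta_1),(\xi,\eta_2)\in\mathcal O\}\geq\varepsilon.
\]
For $\gamma=k\exp(\mu(\gamma))k'$, let $B_\gamma$ be the set of $g$ whose
coordinates $(\xi,\eta,a)$ satisfy
\[
|a|\leq1,\qquad (kP,\gamma\eta),\ (\xi,\eta),\ (k'\xi,P^-)\in\mathcal O.
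\]
All $B_\gamma$ lie in one compact set. Apply (I1) to $(\gamma,\xi)$, and its
analogue for $\sigma^-$ to $(\gamma^{-1},\gamma\eta)$. We find that
$\sigma(\gamma,\xi)$ and $\sigma^-(\gamma,\eta)$ both equal
$\mu(\gamma)+O(1)$. The transformation rule of $\nu^-$ then gives
$m(B_\gamma)\geq\varepsilon e^{-\psi(\mu(\gamma))}$. By (I3),
$\gamma g\exp(-\mu(\gamma))$ is bounded for $g\in B_\gamma$. So if $\gamma$
and $\gamma'$ occur in the sum and $B_\gamma$ meets $B_{\gamma'}$, then
$\gamma'\gamma^{-1}\in\Omega'A_H\Omega'$ for a fixed compact set $\Omega'$. By
properness, the $B_\gamma$ overlap with bounded multiplicity, and (2) follows.
\end{proof}

Put $Tx=x\cdot v^\perp$ and $c_n(x)=c(x,nv^\perp)$ for $n\in\Z$.

\begin{prop}\label{prop:drift}
We have $c_n/n\to v$ almost everywhere as $n\to\pm\infty$, and
$\int c_n\,d\mb=nv$. Moreover,
$\sup_{n\geq1}\int|(c_n)_+-c_n|\,d\mb<\infty$.
\end{prop}

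\begin{proof}
Fix $r>0$ and let $n\geq1$. If $\ell(x),\ell(T^nx)\leq n$, then
$|c_n(x)|\leq C_0n$ by \eqref{eq:return}. The set
$\mathcal K=\{a\in v+\fa_H:|a-v|\geq r,\ |a|\leq C_0\}$ is compact and does
not contain $0$. By Lemma~\ref{lem:psi}\,(2),
$\Psi(a)<\psi(a)-\varepsilon|a|$ for the nonzero $a$ in a closed conical
neighbourhood of $\mathcal K$. Apply Lemmas~\ref{lem:finite} and
\ref{lem:count}\,(1) with $\mathcal A=n\mathcal K$ and $R$ a small multiple of
$n$. We obtain
\begin{equation}\label{eq:LD}
\mb\{|c_n-nv|\geq rn\}\leq Ce^{-\varepsilon n}.
\end{equation}
With Birkhoff's theorem, this proves the first two assertions.

Take $r$ small. If $|a-nv|<rn$, then $a_+-a$ is a nonnegative combination of
simple roots orthogonal to $v$. By Lemma~\ref{lem:psi}\,(3), $\psi$ is
negative on these roots, so $\psi(a)\geq\psi(a_+)+\varepsilon|a_+-a|$. Let
$\mathcal A_j$ be the set of such $a\in nv+\fa_H$ with $j\leq|a_+-a|<j+1$. If
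$w\mu(\gamma)$ is within $2R+2$ of $\mathcal A_j$, then
\[
\psi(w\mu(\gamma))\geq\psi(\mu(\gamma))+\varepsilon j-C(R+1),\qquad
|\mu(\gamma)^\perp-nv^\perp|\leq j+2R+3.
\]
Lemma~\ref{lem:finite} and both parts of Lemma~\ref{lem:count} now give
\[
\mb\{c_n\in\mathcal A_j\}
\leq Ce^{-\varepsilon R}+C(j+R+1)^se^{CR-\varepsilon j}.
\]
If $R$ is a small multiple of $j$, this decays exponentially in $j$, uniformly
in $n$. The contribution of the set $\{|c_n-nv|\geq rn\}$ to the integral is
bounded by \eqref{eq:LD} and the Cauchy--Schwarz inequality.
\end{proof}

\section{Recurrence along walls}\label{sec:walls}

\subsection{Recurrent sets of roots}

For a nonempty subset $I\subset\Delta$ and $R\geq0$, put
\[
\mathcal W_I(R)=\{a\in\fa:|\alpha(a)|\leq R\ (\alpha\in I),\
\alpha(a)\geq-R\ (\alpha\in\Delta\smallsetminus I)\}.
\]
We call $I$ \emph{recurrent} if there are countable sets
$\mathcal Z_n\subset\q$ such that the following hold for each sign $\pm$.
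\begin{enumerate}
\item[(R1)] There are $R$, numbers $R_n\to\infty$ and sets $D_n^\pm\subset Z$
with $\inf_n\mb(D_n^\pm)>0$, as follows. For each $x\in D_n^\pm$ there is
$z\in\mathcal Z_n$ such that $\ell(x),\ell(x\cdot(\pm z))\leq R$, and
$a=\pm c(x,\pm z)$ satisfies
\[
a\in\mathcal W_I(R),\qquad|a|\geq R_n,\qquad
\alpha(a)\geq R_n\quad(\alpha\in\Delta\smallsetminus I).
\]
\item[(R2)] For each $R$, the measure of
\[
\{x:\ x\cdot(\pm z)\in B\text{ and }\pm c(x,\pm z)\in\mathcal W_I(R)
\text{ for some }z\in\mathcal Z_n\}
\]
tends to $0$ as $\mb(B)\to0$, uniformly in $n$.
\end{enumerate}

\begin{prop}\label{prop:wall}
Let $I$ be recurrent and $\alpha\in I$. Then $\ip\psi\alpha>0$, and $m$ is
right invariant under a representative in $K$ of the reflection $s_\alpha$.
\end{prop}

\begin{proof}
Let $P_I=L_IU$ and $P_I^-=L_IU^-$ be the parabolic subgroups containing $P$ and
$P^-$ whose common Levi factor $L_I$ has simple roots $I$. Let $L_I'$ be the
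connected semisimple normal subgroup of $L_I$ generated by its root groups. We
write $\xi_I\in G/P_I$ and $\eta_I\in G/P_I^-$ for the images of $\xi\in\F$ and
$\eta\in\F^-$.

Let $\mathcal M$ be the compact space of nonzero finite measures on $P_I/P$
modulo scalars. The group $P_I$ acts continuously on $\mathcal M$ by $*$. Both
$U$ and the centre of $L_I$ act trivially. Disintegrate $\nu$ over $G/P_I$
into probability measures $\nu_y$, and put
\[
f(g)=[\,g^{-1}*\nu_{gP_I}]\in\mathcal M.
\]
For $gP_I$ in a $\Gamma$-invariant conull set, we have
\begin{equation}\label{eq:equiv}
f(\gamma gp)=p^{-1}*f(g)\qquad(\gamma\in\Gamma,\ p\in P_I).
\end{equation}
Steps 1--3 show that $L_I'$ fixes $f(g)$ for almost every $gP_I$.

\smallskip
\emph{Step 1: invariance along $U^-$.}
Choose $g\in G$ at random, with a law equivalent to $m$. Then choose
$g'\in gN^-$ so that $g'P$ has the law $\nu$ conditioned to be opposite to
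$gP^-$. By \eqref{eq:BMS}, the law of $g'$ is absolutely continuous with
respect to $m$. Write $g'=g\bar ul$ with $\bar u\in U^-$ and
$l\in L_I\cap N^-$. Let $x,x'\in Z$ be the images of $g,g'$. We claim that
\begin{equation}\label{eq:hopf}
\operatorname{Prob}\bigl(x\in D_n^-,\ f(g\bar u)\neq f(g)\bigr)\to0.
\end{equation}

Fix $\varepsilon>0$. Outside an event of probability $\varepsilon$, both $g$
and $g'$ lie in a fixed compact set. If $x\in D_n^-$, take $z$ and $a$ as in
(R1). Then $y=\Gamma g\exp(-a)$ stays in a compact set independent of $n$. So
does
\[
y'=\Gamma g'\exp(-a)=y\,\bar u_al_a,
\]
where $\bar u_a$ and $l_a$ are the conjugates of $\bar u$ and $l$ by $\exp a$.
Indeed, $l_a$ is bounded and $\bar u_a\to1$ as $n\to\infty$. It follows that
$-c(x',-z)=a+O(1)$ lies in $\mathcal W_I(R')$, with $R'$ independent of $n$.

By Lusin's theorem, there is a compact set $E\subset Z$, of measure as close
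to $1$ as we wish, on which $\varsigma$ and $f\circ\varsigma$ are continuous.
By (R2), we can choose $E$ so that, for each $n$, both $x\cdot(-z)$ and
$x'\cdot(-z)$ lie in $E$ outside a further event of probability $\varepsilon$.
Let $\mathcal E_n$ be what remains of the event $\{x\in D_n^-\}$. On
$\mathcal E_n$, both $y$ and $y\bar u_a=y'l_a^{-1}$ lie in the compact set
$\varsigma(E)\Omega_1$, for a fixed compact $\Omega_1\subset L_I$. By
\eqref{eq:equiv}, $f$ is continuous on this set.

Suppose that $(g,g')$ belongs to infinitely many $\mathcal E_n$. Along these
$n$, the distance between
\[
f(y)=\exp(a)*f(g)\quad\text{and}\quad f(y\bar u_a)=\exp(a)*f(g\bar u)
\]
tends to $0$. But $\exp a$ is bounded modulo the centre of $L_I$, so
$f(g\bar u)=f(g)$. Hence the upper limit in \eqref{eq:hopf} is at most
$2\varepsilon$, and the claim is proved.

The probability that $x\in D_n^-$ is bounded below. So \eqref{eq:hopf} shows
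that, for a set of $g$ of positive measure, $f(g\bar u)=f(g)$ holds with
conditional probability $1$. Fix one such $g$ and put $\eta_0=gP^-$. Using
\eqref{eq:equiv}, we obtain a $\Gamma$-invariant $\nu$-conull set
$Y\subset\Lambda$ with the following property.
\begin{enumerate}
\item[$(*)$] Let $\xi,\xi'\in Y$ be opposite to $\eta\in\Gamma\eta_0$. If
$g\in G$ and $\bar u\in U^-$ satisfy $gP_I=\xi_I$, $gP_I^-=\eta_I$ and
$g\bar uP_I=\xi'_I$, then $f(g\bar u)=f(g)$.
\end{enumerate}

\smallskip
\emph{Step 2: simple ideals of $\g$ not contained in $\fl_I$.}
Let $\xi\in Y$. Choose $g$ with $gP=\xi$ and $gP^-\in\Gamma\eta_0$. Let $J$ be
the identity component of the closed subgroup of $L_I$ fixing $f(g)$, and
$\overline J$ its Zariski closure.

Take $\eta\in\Gamma\eta_0$ opposite to $\xi$, and write $\eta_I=guP_I^-$ with
$u\in U$. Take $\xi'\in Y$ close to $\xi$, and write $\xi'_I=g\bar uP_I$ with
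$\bar u\in U^-$. Decompose
\[
u^{-1}\bar u=\bar u_1\,l\,u_1,\qquad
\bar u_1\in U^-,\quad l=l(u,\bar u)\in L_I,\quad u_1\in U.
\]
By \eqref{eq:equiv} and two applications of $(*)$,
\[
f(g)=f(g\bar u)=l^{-1}*f(gu\bar u_1)=l^{-1}*f(gu)=l^{-1}*f(g).
\]
Since $l(u,\bar u)\to1$ as $\xi'\to\xi$, we have $l(u,\bar u)\in J$ for $\xi'$
close enough to $\xi$. These $\xi'$ are Zariski dense, and so are the possible
$\eta$. Hence the rational map $l$ on $U\times U^-$ takes its values in
$\overline J$. It equals $1$ when either argument is $1$. Taking the mixed
second derivative at $(1,1)$, we get
\[
\Lie\overline J\supset\pr_{\fl_I}[\fu,\fu^-].
\]
The subspace $\fu^-+\pr_{\fl_I}[\fu,\fu^-]+\fu$ is an ideal of $\g$. It
therefore contains every simple ideal $\g_j\not\subset\fl_I$, and
$\Lie\overline J\supset\fl_I\cap\g_j$. A linear Lie algebra contains the
derived algebra of its algebraic hull. So $\Lie J$ contains the root spaces of
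$\fl_I\cap\g_j$.

Let $L_I''$ be the subgroup generated by these root spaces, for all such $j$.
It is normal in $L_I$, so it fixes $f(g)$ for every $g$ with $gP_I=\xi_I$.

\smallskip
\emph{Step 3: simple ideals of $\g$ contained in $\fl_I$.}
Let $G_1$ be the product of the noncompact simple factors of $G$ contained in
$L_I$. Then $L_I'=G_1L_I''$, and accordingly $P_I/P=\F_1\times\F''$. The group
$K\cap L_I''$ is transitive on $\F''$. By Step~2, for $\xi\in Y$ the measure
$\nu_{\xi_I}$ is a product, whose first factor is a probability measure
$\kappa(\xi)$ on $\F_1$. As $U^-$ centralizes $G_1$, property $(*)$ gives
$\kappa(\xi)=\kappa(\xi')$ whenever $\xi$ and $\xi'$ are opposite to a common
point of $\Gamma\eta_0$. Such a point always exists, so $\kappa$ is constant.

The closed stabilizer of $[\kappa]$ in $\Ad(G_1)$ thus contains the projection
of $\Gamma$. By Zariski density, its Lie algebra is an ideal $\mathfrak j$ of
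$\g_1$, and the image of $\Gamma$ in the adjoint group of $\g_1/\mathfrak j$
is discrete. By (R1), infinitely many elements of $\Gamma$ have their
projections in a bounded subset of $\Ad(G_1)$. So $\Gamma$ acts on
$\g_1/\mathfrak j$ with infinite kernel. Irreducibility forces
$\mathfrak j=\g_1$. Hence $L_I'$ fixes $f(g)$.

\smallskip
\emph{Step 4: conclusion.}
Now $f(g)$ is the class of the $(K\cap L_I')$-invariant measure on $P_I/P$. For
this measure, the Jacobian of $l\in L_I'$ is $e^{-2\rho(\sigma(l,\cdot))}$.
Thus $(\psi-2\rho)(\sigma(l,\cdot))$ is constant on $P_I/P$. Take
$l=\exp\alpha$ and compare the values at $P$ and $s_\alpha P$. This gives
$\ip\psi\alpha=2\ip\rho\alpha>0$.

Steps 1--3 apply to $\nu^-$ as well, using $D_n^+$. Disintegrate $m$ over
$G/L_I\subset G/P_I\times G/P_I^-$. The conditional measure on $gL_I$, seen on
$L_I$, is given by \eqref{eq:BMS} with $\nu$ replaced by $f(g)$ and $\nu^-$ by
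its counterpart. It is left $L_I'$-invariant, since $L_I'$ has no nontrivial
characters, and it is right $MA$-invariant. As $L_I=L_I'MA$, it is a Haar
measure. So $m$ is right $L_I$-invariant.
\end{proof}

\subsection{The subspace of drifts}

\begin{lem}\label{lem:regular}
The vector $v$ lies in the interior of $\fa^+$.
\end{lem}

\begin{proof}
Suppose that $I=\{\alpha\in\Delta:\alpha(v)=0\}$ is nonempty, and let
$\alpha\in I$. By Proposition~\ref{prop:drift}, $\alpha(c_n)$ has mean zero and
its negative part is bounded in $L^1$. So $\alpha(c_n)$ is bounded in $L^1$.
Since $c_n/n\to v$ and $T$ preserves $\mb$, the set $I$ is recurrent, with
$\mathcal Z_n=\{nv^\perp\}$. Proposition~\ref{prop:wall} gives
$\ip\psi\alpha>0$, contrary to Lemma~\ref{lem:psi}\,(3).
\end{proof}

\begin{lem}\label{lem:b}
There is a subspace $\fb\ni v$ with $\fa=\fb\oplus\fa_H$ such that, for each
$p\in\fb$, we have $c(x,np^\perp)/n\to p$ almost everywhere. If $m$ is right
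invariant under a representative $k$ of $w\in W$, then $w\fb=\fb$.
\end{lem}

\begin{proof}
By Birkhoff's theorem, $b_x(z)=\lim_{n\to\pm\infty}c(x,nz)/n$ exists almost
everywhere and in $L^1$. The difference
\[
c(x\cdot z',nz)-c(x,nz)=c(x\cdot nz,z')-c(x,z')
\]
is bounded in $L^1$. So $b_x(z)$ is invariant under each translation of $x$ by
$\q$, and hence additive in $z$, almost everywhere. Also $|b_x(z)|\leq C|z|$
and $b_x(v^\perp)=v$. By Lemma~\ref{lem:regular}, $b_x(z)$ is in the interior
of $\fa^+$ for $z$ near $v^\perp$. Fix such a $z$.

Let $g,g'$ be typical points with $gP=g'P$, and $x,x'$ their images in $Z$. Put
$a_n=c(x,nz)$, which lies in $\fa^+$ for large $n$. By Poincar\'e recurrence,
$\Gamma g\exp a_n$ is bounded along a subsequence. Then so is
$\Gamma g'\exp a_n$, and $c(x',nz)=a_n+O(1)$ along this subsequence. Thus
$b_x(z)$ depends only on $gP$. Letting $n\to-\infty$, we see that it depends
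only on $gP^-$. Any two points of $\F$ are both opposite to all points of some
set of positive $\nu^-$-measure. So $b_x(z)$ is almost everywhere constant, by
Fubini's theorem. By additivity, this holds for all $z$. We obtain a linear map
$b:\q\to\fa$ with $b(z)^\perp=z$. Let $\fb$ be its image.

For the last assertion, let $p\in\fb$, and let $x,x'$ be the images of a random
$g$ and of $gk$. Put $a_n=c(x,n(wp)^\perp)$ and $a_n'=wc(x',np^\perp)$. With
probability close to $1$, both $\Gamma g\exp a_n$ and $\Gamma g\exp a_n'$ lie
in a compact set independent of $n$. Since $(a_n-a_n')^\perp=o(n)$, inequality
\eqref{eq:return} gives $a_n-a_n'=o(n)$ in probability. Hence
$wp=b((wp)^\perp)\in\fb$.
\end{proof}

\subsection{Crossing the boundary of the chamber}

The vector $c(x,np^\perp)$ follows $\fb$ only up to an error $o(n)$, whereas
(R1) asks for a bounded error in some roots. We correct the error by moving in
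the direction of $v$.

\begin{lem}\label{lem:facet}
Let $p\in\fb$ be a nonzero vector on the boundary of $\fa^+$. Then there is a
recurrent set $I$ all of whose elements vanish on $p$.
\end{lem}

\begin{proof}
The function $\varphi(a)=\min_{\alpha\in\Delta}\alpha(a)$ is Lipschitz and
superadditive, with $\varphi(p)=0<\varphi(v)$. Put $z_n=np^\perp$ and
$\mathcal Z_n=z_n+\Z v^\perp$. Call $E\subset Z$ \emph{uniform} if, for some
$C$, all $x\in E$ and all $k\geq0$,
\[
\ell(x)\leq C,\qquad|c_{\pm k}(x)|\leq Ck,\qquad
\varphi(\pm c_{\pm k}(x))\geq\tfrac12k\varphi(v)-C.
\]
By Proposition~\ref{prop:drift}, there are uniform sets of measure arbitrarily
close to $1$.

Let $E$ be uniform, $B\subset Z$ a Borel set and $R:B\to[1,\infty)$ a Borel
function. We claim that, for each sign,
\begin{multline}\label{eq:mult}
\mb\bigl\{x\in E:\text{for some }z\in\mathcal Z_n,\
y=x\cdot(\pm z)\in B\\
\text{and }|\varphi(\pm c(x,\pm z))|\leq R(y)\bigr\}
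\leq C_E\int_BR\,d\mb.
\end{multline}
We treat the sign $+$; the other is symmetric. Fix $y\in B$, and put
$x_k=y\cdot(-z_n-kv^\perp)$ and $a_k=c(x_k,z_n+kv^\perp)$. For $k>k'$ we have
$a_k=c_{k-k'}(x_k)+a_{k'}$. If $x_k\in E$, it follows that
\[
\varphi(a_k)-\varphi(a_{k'})\geq\tfrac12(k-k')\varphi(v)-C.
\]
So at most $C_ER(y)$ integers $k$ satisfy $x_k\in E$ and
$|\varphi(a_k)|\leq R(y)$. Summing over $k$ and using the invariance of $\mb$,
we get \eqref{eq:mult}. Since $|\varphi|\leq R$ on $\mathcal W_I(R)$, this
proves (R2) for every nonempty $I$.

To obtain (R1), fix a uniform set $E$ with $\mb(E)\geq3/4$. Let $r$ be the first
return time of $T$ to $E$, which is integrable on $E$ by Kac's lemma. Consider
the $x\in E$ with $x\cdot z_n\in E$; they have measure at least $1/2$. As
$k\to\pm\infty$, we have $\varphi(c(x,z_n+kv^\perp))\to\pm\infty$. So, for almost
every such $x$, there is a largest $k$ such that
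\[
y=x\cdot(z_n+kv^\perp)\in E\quad\text{and}\quad\varphi(a)\leq0,
\quad\text{where }a=c(x,z_n+kv^\perp).
\]
At the next return to $E$, the value of $\varphi$ is positive. Hence
$|\varphi(a)|\leq Cr(y)$. By \eqref{eq:mult}, the set of $x$ with $r(y)>r_0$ has
measure at most $C\int_{r>r_0}r\,d\mb$. This is less than $1/8$ for some $r_0$
independent of $n$. Using Lemma~\ref{lem:b}, we obtain for large $n$ a set
$D_n$ of measure at least $1/4$ on which, uniformly,
\[
-C\leq\varphi(a)\leq0,\qquad c(x,z_n)=np+o(n).
\]
Now $a=c(x,z_n)+c_k(x\cdot z_n)$ with $x\cdot z_n\in E$, and both $\varphi(a)$
and $\varphi(c(x,z_n))$ are $o(n)$. Superadditivity gives $k=o(n)$, whatever
the sign of $k$. So $a=np+o(n)$ on $D_n$.

Pass to a subsequence along which the images of $\mb|_{D_n}$ under
$x\mapsto(\alpha(a))_{\alpha\in\Delta}$ converge as measures on the compact
space $[-C,+\infty]^\Delta$. For some $I$, the limit gives positive mass to the
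points whose finite coordinates are exactly those in $I$. This set $I$ is
nonempty because $\varphi(a)\leq0$. Its elements vanish on $p$ because
$a=np+o(n)$. If $R$ is large and $R_n\to\infty$ slowly enough, we get subsets
$D_n^+\subset D_n$ as in (R1). Let $D_n^-$ be the set of the corresponding
points $y$. Its measure is bounded below by \eqref{eq:mult}, so (R1) also holds
for the sign $-$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dense}}

The polyhedral cone $\fb\cap\fa^+$ contains $v$ in its interior relative to
$\fb$. Since $\dim\fb=s\geq2$, each of its facets has a nonzero vector in its
relative interior. By Lemma~\ref{lem:facet}, Proposition~\ref{prop:wall} and
Lemma~\ref{lem:b}, each facet lies in the kernel of a simple root $\alpha$ with
$s_\alpha\fb=\fb$. As $\alpha(v)\neq0$, such a root belongs to $\fb$.

Hence $\fb\cap\fa^+$ is cut out in $\fb$ by the roots in
$\Delta'=\Delta\cap\fb$. Their reflections generate a group $W'$ preserving
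$\fb$, and some element of $W'$ moves $-v$ into $\fb\cap\fa^+$. Since $v$ is
regular, this is the longest element of $W$. It lies in no proper standard
parabolic subgroup of $W$, so $\Delta'=\Delta$.

Therefore $\fa\cap[\g,\g]\subset\fb$ and $\fa_H\cap[\g,\g]=0$. In particular $H$
has no roots, and $d(H)=\dim\fa_H\leq k$, where $k$ is the dimension of the
intersection of $\fa$ with the centre of $\g$. By Fact~\ref{fact:cd}, the
cohomological dimension of $\Gamma$ is
\[
d(S)+k-\dim\fa_H\geq d(S).
\]

The projection $\Gamma\to S$ is injective by irreducibility. Its image is
discrete: the identity component of its closure centralizes the image of
$[\Gamma,\Gamma]$, which is discrete and Zariski dense in $S$. Apply
Fact~\ref{fact:cd} to the Riemannian symmetric space of $S$. It shows that the
image is a uniform lattice and that $\dim\fa_H=k$. Thus $s=\rank_\R S$. \qed

\section{Proof of Theorem~\ref{thm:irred}}\label{sec:irred}

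Let $\Gamma\bs G/H$ be any compact Clifford--Klein form, and put
$d=d(G)-d(H)$. After passing to a subgroup of finite index, the Zariski closure
of $\Gamma$ is a connected group $\mathbf L\ltimes\mathbf U$, with $\mathbf L$
reductive and $\mathbf U$ unipotent. We may also assume that the projection
$\Gamma'$ of $\Gamma$ to $\mathbf L$ lies in $L=\mathbf L(\R)^\circ$. By
Mostow's theorem, we may conjugate $\Gamma$ so that $L$ is $\theta$-stable.

\begin{lem}\label{lem:ss}
The projection $\Gamma\to\Gamma'$ is an isomorphism, and $\Gamma'$ is a discrete
subgroup acting properly and cocompactly on $G/H$.
\end{lem}

\begin{proof}
The projection is a limit of $G$-conjugates of the inclusion. In particular, it
preserves the Jordan projection $\lambda(\gamma)=\lim\mu(\gamma^n)/n$.

We first show that $H^d(\Gamma';\R)\neq0$, using fibre integration as in
\cite{Tho} and \cite{Mor17}. The map $\Gamma\bs G/K_H\to\Gamma\bs G/H$ is a
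homotopy equivalence. So the invariant volume form of $G/H$ gives a nonzero
class of degree $d+\dim K/K_H$ on $\Gamma\bs G/K_H$. Since $\Gamma$ has
cohomological dimension $d$, integration along the fibres of
$\Gamma\bs G/K_H\to\Gamma\bs G/K$ is injective in this degree. We get an
invariant $d$-form on $G/K$ which pairs nontrivially with a $d$-cycle of
$\Gamma$. Integration over geodesic simplices extends this pairing to a
continuous conjugation-invariant function on $\operatorname{Hom}(\Gamma,G)$. It
is therefore nonzero at the projection, so $H^d(\Gamma';\R)\neq0$.

By Auslander's theorem \cite[Th.~8.24]{Rag72}, the closure of the image of
$\Gamma$ in $\Ad(L)$ has solvable identity component. By Zariski density, this
image is discrete. The kernel $\Gamma_0'$ of $\Gamma'\to\Ad(L)$ maps with
finite kernel to $L/[L,L]$, and hence to the abelianization of $\Gamma'$. So
$\Gamma_0'$ is a finitely generated abelian group. Thus $\Gamma'$ has finite
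cohomological dimension $d'$ over $\R$, and $d'\geq d$. The group
$\Gamma\cap\mathbf U$ is a finitely generated torsion-free nilpotent group, say
of Hirsch length $h$. The top corner of the Hochschild--Serre spectral sequence
gives $d\geq d'+h$. Hence $h=0$ and $\Gamma\simeq\Gamma'$.

It follows that $\Gamma_0'$ embeds in the abelianization of $\Gamma$, so it is
undistorted in $\Gamma$. By Fact~\ref{fact:sharp}, $|\lambda|$ is a proper
function on $\Gamma_0'$. Thus $\Gamma_0'$ is discrete, and so is $\Gamma'$.
Since $\Gamma'$ has reductive Zariski closure, $\mu(\Gamma')$ lies within
bounded distance of $\lambda(\Gamma')=\lambda(\Gamma)$ (Benoist \cite{Ben97};
see \cite[Th.~4.12]{GGKW17}). By Fact~\ref{fact:sharp}, the latter set lies in a
closed cone meeting $\mu(H)$ only at $0$. We conclude by Fact~\ref{fact:cd}.
\end{proof}

Choose an Iwasawa decomposition of $G$ with $\fa_L\subset\fa$ and
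$\n_L\subset\n$. After conjugating $H$ by an element of $K$, we also have
$\fa_H\subset\fa$ and $\n_H\subset\n$.

\begin{lem}\label{lem:orbit}
The space $L/(L\cap H)$ is of reductive type and has real corank at least $s$.
The group $\Gamma'$ acts properly and cocompactly on it.
\end{lem}

\begin{proof}
We have $L\cap H=(K_L\cap K_H)\exp(\p_L\cap\p_H)$, so the space is of reductive
type. Let $\p'$ be the orthogonal complement of $\p_L\cap\p_H$ in $\p_L$. Then
$L=K_L\exp(\p')(L\cap H)$ by \cite[Lem.~2.7]{Kob89}. Since $\p'\cap\p_H=0$ and
$G/K$ is nonpositively curved, the distance from $\exp(-X)K$ to $H/K_H$ is at
least $\varepsilon|X|$ for $X\in\p'$. So $L/(L\cap H)\to G/H$ is a proper
embedding. This gives the last assertion.

By Fact~\ref{fact:cd}, $d(L)-d(L\cap H)=d$. The split solvable subalgebra
$\fs=(\fa_L+\n_L)\cap(\fa_H+\n_H)$ of $\fl\cap\h$ has dimension at most
$d(L\cap H)$. Comparing dimensions in the injection
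\[
(\fa_L+\n_L)/\fs\to(\fa+\n)/(\fa_H+\n_H),
\]
we see that it is bijective and that $\dim\fs=d(L\cap H)$. So $\fs$ is a maximal
split solvable subalgebra of $\fl\cap\h$, and it contains a conjugate of
$\fa_{L\cap H}$. This conjugate meets $\n_L$ trivially. Therefore
$(\fa_L+\n_L)/(\fs+\n_L)$ has dimension at most the real corank of
$L/(L\cap H)$. It surjects onto $\fa/\fa_H$, which has dimension $s$.
\end{proof}

Now suppose that $\Gamma$ is irreducible and $s\geq2$. The Zariski closures of
$\Gamma$ and $\Gamma'$ have the same simple quotients, so $\Gamma'$ is
irreducible too. Apply Theorem~\ref{thm:dense} to $\Gamma'\bs L/(L\cap H)$. It
shows that $\Gamma\simeq\Gamma'$ projects isomorphically onto an irreducible
uniform lattice in the noncompact part $S$ of $\Ad(L)$, and that
$\rank_\R S\geq2$.

By Margulis' superrigidity \cite[Ch.~IX, Th.~6.15]{Mar91}, the image of any real
linear representation of such a lattice has semisimple Zariski closure. Hence
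$\mathbf U$ is trivial, $\Gamma=\Gamma'$, and $L\to S$ has compact kernel. So
$\Gamma$ is a uniform lattice in $L$, and $L$ acts properly and cocompactly on
$G/H$. Finally, $\rank_\R L\geq s$ by Lemma~\ref{lem:orbit}, and
$\rank_\R L\leq s$ because properness gives $\fa_L\cap\fa_H=0$. \qed

\section{Proofs of Theorem~\ref{thm:simple} and Corollary~\ref{cor:SL}}

\subsection{Decompositions of simple Lie algebras}

\begin{fact}[Onishchik \cite{Oni69}]\label{fact:oni}
Up to automorphisms and order, the decompositions $\g=\g'+\g''$ of a complex
simple Lie algebra into two proper subalgebras reductive in $\g$ are those in
Table~\ref{table:oni}.
\end{fact}

\begin{table}[ht]
\centering
\begin{tabular}{llll}\toprule
$\g$ & $\g'$ & $\g''$ & $\z$\\ \midrule
$\fsl(2n,\C)$ $(n\geq2)$ & $\fsp(n,\C)$ & $\fsl(2n-1,\C)\oplus\z$ & $0,\ \C$\\
$\so(2n,\C)$ $(n\geq4)$ & $\so(2n-1,\C)$ & $\fsl(n,\C)\oplus\z$ & $0,\ \C$\\
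$\so(4n,\C)$ $(n\geq2)$ & $\so(4n-1,\C)$ & $\fsp(n,\C)\oplus\z$
 & $0,\ \C,\ \fsl(2,\C)$\\
$\so(7,\C)$ & $\g_{2,\C}$ & $\so(5,\C)\oplus\z$ & $0,\ \C$\\
$\so(7,\C)$ & $\g_{2,\C}$ & $\so(6,\C)$ & ---\\
$\so(8,\C)$ & $\so(7,\C)$ & $\spin(7,\C)$ & ---\\
$\so(16,\C)$ & $\so(15,\C)$ & $\spin(9,\C)$ & ---\\ \bottomrule
\end{tabular}
\medskip
\caption{Decompositions of complex simple Lie algebras}\label{table:oni}
\end{table}

The next lemma should be compared with \cite{BT}, where the first assertion is
obtained for proper actions under further hypotheses.

\begin{lem}\label{lem:decomp}
Let $G$ be simple and noncompact, and $L$ a connected $\theta$-stable algebraic
subgroup acting cocompactly on $G/H$. Let $\bar\h$ be the algebraic hull of $\h$.
Then $\g=\fl+\bar\h$. If moreover $\g$ is complex and $\fl,\h\neq\g$, one of the
following holds:
\begin{enumerate}
\item[\textup{(1)}] the complex spans of $\fl$ and $\bar\h$ form a pair in
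Table~\ref{table:oni}, and each of $\fl,\bar\h$ contains the first summand of its
entry;
\item[\textup{(2)}] $\g=\so(8,\C)$, one of $\fl,\bar\h$ is a real form of $\g$,
and the other is isomorphic to $\so(7,\C)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be a nontrivial irreducible finite-dimensional $\g_\C$-module. It
integrates to a finite cover of $G$. If $V^\h$ and $(V^*)^\fl$ were both nonzero,
cocompactness would give a nonzero bounded matrix coefficient. By
irreducibility all matrix coefficients would then be bounded, which is
impossible.

Now consider the simply connected compact group with Lie algebra
$\fk+\sqrt{-1}\p$, and the closures of the analytic subgroups corresponding to
$\fk_L+\sqrt{-1}\p_L$ and $\fk_H+\sqrt{-1}\p_H$. By the Peter--Weyl theorem, they
have only one double coset. Complexifying, we get $\g=\fl+\bar\h$.

Suppose that $\g$ is complex, and let $\fl^c,\h^c\subset\g$ be the complex spans
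of $\fl,\bar\h$. The projection of $\bar\h$ to a simple ideal $\fs$ of $\h^c$ is
either $\fs$ or a real form. In the latter case, let $\tau$ be the conjugation,
and $\fm$ the projection of $\fl^c\cap\h^c$ to $\fs$. From
$\h^c=(\fl^c\cap\h^c)+\bar\h$ we get $\fs=\fm+\tau\fm$. By Fact~\ref{fact:oni},
either $\fm=\fs$ or $(\fs,\fm)\simeq(\so(8,\C),\so(7,\C))$. The same holds with
the roles of $\fl$ and $\bar\h$ exchanged.

If $\fl^c$ and $\h^c$ are both proper, they appear in Table~\ref{table:oni}. Take
for $\fs$ a first summand. It is not $\so(8,\C)$, and $\fm=\fs$ would force the
other entry to have codimension at most $3$ in $\g$. So (1) holds.

Otherwise one of $\fl,\bar\h$ is a real form of $\g$. They cannot both be real
forms: their intersection would be zero, whereas the product of the two
conjugations, like any automorphism of $\g$, has a nonzero fixed vector. So the
span of the other one is $\so(7,\C)\subset\so(8,\C)$. Counting dimensions gives
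(2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:simple}}

Let $\Gamma\bs G/H$ be a compact Clifford--Klein form, and let $L$ be as in
Section~\ref{sec:irred}. By Lemma~\ref{lem:ss}, $\Gamma$ is irreducible if $\fl$
is simple, or is the sum of a simple ideal and a compact centre.

Suppose that $\fl$ is not simple. Apply Lemma~\ref{lem:decomp} and
Fact~\ref{fact:oni}, after complexifying if $\g$ is absolutely simple. We find
that $\fl$ corresponds to an entry $\g''$ with $\z\neq0$, and that $\h=\bar\h$
corresponds to $\g'$. Outside the first row, $(\g,\h)$ is a symmetric pair of
rank one, or $(\so(4,3),\g_{2(2)})$, or $(\so(7,\C),\g_{2,\C})$. In these cases
$s\leq1$. In the first row, the centre of $\fl$ can be noncompact only if
$(\g,\h)=(\fsl(2n,\K),\fsp(n,\K))$ with $\K=\R$ or $\C$. This is excluded by
Fact~\ref{fact:benoist}.

So $\Gamma$ is always irreducible. By Theorem~\ref{thm:irred} and its proof,
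$\Gamma\bs G/H$ is standard, $L$ acts properly on $G/H$, and
\begin{equation}\label{eq:ranks}
\rank_\R L+\rank_\R H=\rank_\R G,\qquad\rank_\R L\geq2.
\end{equation}

Let $H$ be noncompact, so that $L\neq G$. Suppose that $\g$ is complex. In every
row of Table~\ref{table:oni}, the ranks of the first summands add up to more
than $\rank\g$. So \eqref{eq:ranks} leaves only case (2) of
Lemma~\ref{lem:decomp}, with $\fl\simeq\so(7,\C)$ and $\h\simeq\so(7,1)$.

Suppose that $\g$ is absolutely simple. The centre of $\bar\h$ has dimension at
most one, so $\h=\bar\h$. Thus $\g=\fl+\h$ with $\fl\cap\h$ compact. By
\cite[Table~2]{Oni69} (see \cite[Table~1]{BT}), up to order and compact ideals,
such decompositions into noncompact subalgebras are
\begin{align*}
\mathfrak{su}(2n,2)&=\mathfrak{su}(2n,1)+\fsp(n,1),&
\so(2n,2)&=\so(2n,1)+\mathfrak{su}(n,1),\\
\so(4n,4)&=\so(4n,3)+\fsp(n,1),&
\so(8,8)&=\so(8,7)+\spin(8,1),\\
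\so(4,3)&=\g_{2(2)}+\so(4,1).
\end{align*}
The condition $\rank_\R L\geq2$ leaves the last three. This proves
(A)~$\Rightarrow$~(B).

Conversely, for the triples in Table~\ref{table:main}, the group $L$ acts
properly and cocompactly on $G/H$ (\cite{KY05}, \cite{BT}). Compact ideals of
$\h$ do not affect this. Any torsion-free uniform lattice of $L$ then gives (A).
\qed

\subsection{Proof of Corollary~\ref{cor:SL}}

Suppose that $\Gamma\bs G/H$ is compact, where $G=\SL(n,\K)$. By
Theorem~\ref{thm:simple} and Fact~\ref{fact:cd}, we have $s=1$. Thus $H$ has real
rank $r=n-2\geq1$. Put $e=\dim_\R\K$ and $d=d(G)-d(H)$.

By \cite[Prop.~1.14]{KT}, $\Gamma$ is word hyperbolic with
$\dim\partial\Gamma=d-1$, and it is an Anosov subgroup. So, for some $i\leq n/2$,
there are continuous equivariant maps $\xi^i,\xi^{n-i}$ from $\partial\Gamma$ to
the Grassmannians of $\K^n$, with $\xi^i(x)\subset\xi^{n-i}(x)$ and
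$\xi^i(x)\oplus\xi^{n-i}(y)=\K^n$ for $x\neq y$. We bound $d$ as in \cite{KT}. If
$i\geq2$, we can locally choose a line in $\xi^i(x)$ lying in a fixed hyperplane.
This embeds $\partial\Gamma$ locally into $\mathbb P^{n-2}(\K)$. If $i=1$, the
image of $\xi^1$ has no interior. Otherwise it would be all of
$\mathbb P^{n-1}(\K)$ by minimality, contradicting transversality. In both cases
\[
d\leq e(n-1).
\]

If $H$ is reducible on $\K^n$, it lies in a group
$H'=\mathrm S(\GL(j,\K)\times\GL(n-j,\K))$ of larger real rank. Then
$d>d(G)-d(H')=ej(n-j)\geq e(n-1)$, a contradiction.

So $H$ is irreducible, and its roots span $\fa_H$. The orbit of its highest
restricted weight under its Weyl group spans $\fa_H$ and has at most $n=r+2$
elements. In a root system of rank $r$, a spanning orbit has at least $2r$
elements, unless the system is of type $A_r$ and the orbit is a regular simplex.

Suppose that the orbit is such a simplex and $r\geq2$. Since $n=r+2$, its $r+1$
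vertices have multiplicity one, and the remaining weight is $0$. No vertex is a
root, so the zero weight space is $H$-invariant. This is a contradiction.

Hence either $n=3$ and $r=1$, or $n=4$, $r=2$ and the orbit has four elements. In
both cases the weights, with multiplicities, are symmetric about $0$, and
$r=\lfloor n/2\rfloor$. Therefore $\mu(H)=\{a\in\fa^+:(-a)_+=a\}$, which
contradicts Fact~\ref{fact:benoist}. \qed

\begin{thebibliography}{99}

\bibitem{Ben96} Y. Benoist, \emph{Actions propres sur les espaces homog\`enes
r\'eductifs}, Ann. of Math. 144 (1996).

\bibitem{Ben97} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes
lin\'eaires}, Geom. Funct. Anal. 7 (1997).

\bibitem{BQ16} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive
groups}, Springer, 2016.

\bibitem{BT} M. Boche\'nski and A. Tralle, \emph{A solution of the problem of
standard compact Clifford--Klein forms}, arXiv:2403.10539.

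\bibitem{EK03} M. Einsiedler and A. Katok, \emph{Invariant measures on
$G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{FL} M. Fr\k{a}czyk and M. Lee, \emph{Discrete subgroups with finite
Bowen--Margulis--Sullivan measure in higher rank}, arXiv:2305.00610.

\bibitem{GGKW17} F. Gu\'eritaud, O. Guichard, F. Kassel and A. Wienhard,
\emph{Anosov representations and proper actions}, Geom. Topol. 21 (2017).

\bibitem{KKR11} B. Kalinin, A. Katok and F. Rodriguez Hertz, \emph{Nonuniform
measure rigidity}, Ann. of Math. 174 (2011).

\bibitem{Kas12} F. Kassel, \emph{Deformation of proper actions on reductive
homogeneous spaces}, Math. Ann. 353 (2012).

\bibitem{KMT} F. Kassel, Y. Morita and N. Tholozan, \emph{Compact quotients of
homogeneous spaces and homotopy theory of sphere bundles}, arXiv:2601.05857.

\bibitem{KT} F. Kassel and N. Tholozan, \emph{Sharpness of proper and cocompact
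actions on reductive homogeneous spaces}, arXiv:2410.08179.

\bibitem{KZ} D. M. Kim and A. Zimmer, \emph{Measurable boundary maps and
Patterson--Sullivan measures for non-Borel Anosov groups on the Furstenberg
boundary}, arXiv:2603.28694.

\bibitem{KL06} B. Kleiner and B. Leeb, \emph{Rigidity of invariant convex sets
in symmetric spaces}, Invent. Math. 163 (2006).

\bibitem{Kob89} T. Kobayashi, \emph{Proper action on a homogeneous space of
reductive type}, Math. Ann. 285 (1989).

\bibitem{Kob92} T. Kobayashi, \emph{A necessary condition for the existence of
compact Clifford--Klein forms of homogeneous spaces of reductive type}, Duke
Math. J. 67 (1992).

\bibitem{Kob96} T. Kobayashi, \emph{Criterion for proper actions on homogeneous
spaces of reductive groups}, J. Lie Theory 6 (1996).

\bibitem{Kob01} T. Kobayashi, \emph{Discontinuous groups for non-Riemannian
homogeneous spaces}, in: Mathematics unlimited---2001 and beyond, Springer,
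2001.

\bibitem{KY05} T. Kobayashi and T. Yoshino, \emph{Compact Clifford--Klein forms
of symmetric spaces---revisited}, Pure Appl. Math. Q. 1 (2005).

\bibitem{LZ95} F. Labourie and R. J. Zimmer, \emph{On the non-existence of
cocompact lattices for $\SL(n)/\SL(m)$}, Math. Res. Lett. 2 (1995).

\bibitem{Mar91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie
groups}, Springer, 1991.

\bibitem{Mar97} G. A. Margulis, \emph{Existence of compact quotients of
homogeneous spaces, measurably proper actions, and decay of matrix
coefficients}, Bull. Soc. Math. France 125 (1997).

\bibitem{MST} D. Monclair, J.-M. Schlenker and N. Tholozan,
\emph{Gromov--Thurston manifolds and anti-de Sitter geometry}, preprint, 2023.

\bibitem{Mor17} Y. Morita, \emph{A cohomological obstruction to the existence of
compact Clifford--Klein forms}, Selecta Math. 23 (2017).

\bibitem{Mor19} Y. Morita, \emph{Semisimple symmetric spaces that do not model
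any compact manifold}, J. Lie Theory 29 (2019).

\bibitem{Oni69} A. L. Onishchik, \emph{Decompositions of reductive Lie groups},
Math. USSR-Sb. 9 (1969).

\bibitem{Pat76} S. J. Patterson, \emph{The limit set of a Fuchsian group}, Acta
Math. 136 (1976).

\bibitem{Qui02a} J.-F. Quint, \emph{Divergence exponentielle des sous-groupes
discrets en rang sup\'erieur}, Comment. Math. Helv. 77 (2002).

\bibitem{Qui02b} J.-F. Quint, \emph{Mesures de Patterson--Sullivan en rang
sup\'erieur}, Geom. Funct. Anal. 12 (2002).

\bibitem{Qui05} J.-F. Quint, \emph{Groupes convexes cocompacts en rang
sup\'erieur}, Geom. Dedicata 113 (2005).

\bibitem{Rag72} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups},
Springer, 1972.

\bibitem{Sha00} Y. Shalom, \emph{Rigidity, unitary representations of semisimple
groups, and fundamental groups of manifolds with rank one transformation
group}, Ann. of Math. 152 (2000).

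\bibitem{Tho} N. Tholozan, \emph{Volume and non-existence of compact
Clifford--Klein forms}, arXiv:1511.09448.

\bibitem{Zim94} R. J. Zimmer, \emph{Discrete groups and non-Riemannian
homogeneous spaces}, J. Amer. Math. Soc. 7 (1994).

\end{thebibliography}

\end{document}
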